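\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\WP}{\Omega^{\mathrm{WP}}}
\newcommand{\sixj}[6]{\left\{\begin{smallmatrix}#1&#2&#3\\#4&#5&#6\end{smallmatrix}\right\}}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}

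\title[Weil--Petersson integrals of non-simple geodesics]{Crossing extraction and Weil--Petersson integrals of non-simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend Mirzakhani's integration formula from simple closed geodesics to arbitrary primitive closed geodesics, on hyperbolic surfaces of any genus with or without boundary. The new ingredient is an exact evaluation of the integral over the Teichm\"uller space of the filled subsurface. The answer is an absolutely convergent state integral with one variable for each face and one $\mathfrak{sl}_2(\RR)$ $6j$-symbol for each crossing. This proves, for closed geodesics, the Feynman rules for Jackiw--Teitelboim gravity conjectured by Jafferis, Kolchmeyer, Mukhametzhanov and Sonner. The proof rests on two geometric identities, crossing extraction and cuff capping, which are modelled on the crown recursion and the dilaton-type equation of Huang and Telpukhovskiy.
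\end{abstract}
\maketitle

\section{Introduction}

Closed geodesics are the vacuum loops of a matter field on a hyperbolic surface. A loop of length $\ell$, traversed by a field of dimension $\Delta>0$, enters the one-loop determinant (that is, the Selberg zeta function) with the weight
\[
\psi_\Delta(\ell):=\frac{e^{-\Delta\ell}}{1-e^{-\ell}}.
\]
Jackiw--Teitelboim gravity and the theory of random surfaces both ask for the Weil--Petersson integral of this weight, summed over the geodesics of a given topological type. For simple geodesics the answer is Mirzakhani's integration formula \cite{Mi}.

For a geodesic with crossings, her argument leaves behind an integral over the Teichm\"uller space of the subsurface that the geodesic fills. Anantharaman and Monk \cite{AM1,AM2} made this reduction and built coordinates adapted to the geodesic. They obtained enough control on the resulting \emph{volume functions} to prove that random surfaces have near-optimal spectral gap, but note that the precise nature of these functions is unknown \cite[\S1.1]{AM2}. Le Guilloux \cite{LG} has since studied them on a fixed surface, for an arbitrary type, by means of pseudo-convolutions. As far as we know, the Teichm\"uller integral has not been evaluated in general.

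Physics suggests an answer. Mertens, Turiaci and Verlinde \cite{MTV} found Feynman rules for matter lines on the disk in which every crossing contributes a $6j$-symbol, much as in two-dimensional gauge theory with compact group \cite{Wi}. Jafferis, Kolchmeyer, Mukhametzhanov and Sonner conjectured that the rules hold on every topology and apply to closed geodesics \cite[\S2.3]{JKMS}, \cite{JKMS2}. Their evidence includes a computation for the figure-eight geodesic on a pair of pants.

Our goal is to prove these rules for all primitive closed geodesics. The conjecture also covers lines which end on an asymptotic boundary, and we do not treat those.

The method comes from the work of Huang and Telpukhovskiy on flippered surfaces \cite{HT}. They cut a crown along arcs which spiral to its neck. The neck length is then a sum of independent contributions, so a Fourier transform turns the volume into a product \cite[\S5.4, \S5.6]{HT}. They also observe that the derivative of the crown volume at neck length $2\pi i$ gives the volume of a disk \cite[\S6.1]{HT}, in the spirit of Do and Norbury \cite{DN}. We apply these two ideas to all faces of a closed geodesic.

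\subsection{Diagrams and their Teichm\"uller integrals}

We use the following notation.
\begin{itemize}
\item A \emph{diagram} $\gamma$ is a connected four-valent graph in a closed oriented surface, all of whose faces are open disks. Its vertices are called \emph{crossings}, and $\calF$ is its set of faces.
\item Going straight through every crossing splits $\gamma$ into closed curves $\gamma_1,\dots,\gamma_k$. We give each $\gamma_j$ an orientation and a \emph{weight} $\Delta_j>0$.
\item For $H\subseteq\calF$, the surface $\Sigma_H$ is obtained by puncturing each face in $H$ once. The case $H=\varnothing$ is allowed.
\item The pair $(\gamma,H)$ is \emph{geodesic} if $\chi(\Sigma_H)<0$ and the $\gamma_j$ are geodesics for some complete metric of negative curvature on $\Sigma_H$. Every connected system of crossing primitive closed geodesics is represented by such a pair (Lemma~\ref{lem:exist}).
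\item For $\vec b\in\RR^H$, $\calT_{\Sigma_H}(\vec b)$ is the Teichm\"uller space of hyperbolic structures with \emph{cuffs} (geodesic boundaries, or cusps) of lengths $|b_f|$. Its Weil--Petersson volume form is $\WP=\bigwedge\dd\ell\wedge\dd\tau$ in Fenchel--Nielsen coordinates \cite{Wo}.
\item A gamma function containing $\pm$ stands for the product over all choices of signs.
\end{itemize}

\begin{definition}[Teichm\"uller integral]
Writing $\ell_j$ for the hyperbolic length of $\gamma_j$, set
\[
Z_H(\vec b):=\int_{\calT_{\Sigma_H}(\vec b)}\prod_{j=1}^k\psi_{\Delta_j}(\ell_j)\;\WP,
\qquad
\widehat Z_H(\vec s):=\int_{\RR^H}Z_H(\vec b)\,e^{i\vec s\cdot\vec b}\,\dd\vec b .
\]
\end{definition}

\begin{definition}[$6j$-symbol]\label{def:6j}
For $s_1,\dots,s_4\in\RR$ and $0<c<\min(\Delta,\Delta')$, let
\begin{align*}
\MM&:=\frac1{2\pi i}\int_{\mathrm{Re}\,w=c}\Gamma(w+is_1\pm is_2)\,\Gamma(w+is_3\pm is_4)\\
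&\hspace{11em}\cdot\frac{\Gamma(\Delta-w)\,\Gamma(\Delta'-w-is_1-is_3)}{\Gamma(\Delta+w)\,\Gamma(\Delta'+w+is_1+is_3)}\,\dd w,\\
\WW&:=\frac{\MM}{\Gamma(\Delta+is_1\pm is_2)\Gamma(\Delta+is_3\pm is_4)\Gamma(\Delta'-is_3\pm is_2)\Gamma(\Delta'-is_1\pm is_4)}.
\end{align*}
The \emph{$6j$-symbol} $\sixj{\Delta}{s_1}{s_2}{\Delta'}{s_3}{s_4}$ is
\[
\WW\cdot\sqrt{\Gamma(\Delta\pm is_1\pm is_2)\Gamma(\Delta'\pm is_2\pm is_3)\Gamma(\Delta\pm is_3\pm is_4)\Gamma(\Delta'\pm is_4\pm is_1)}.
\]
\end{definition}

Here $\WW$ is Groenevelt's Wilson function \cite{Gr}, and this is the symbol used in \cite{MTV,JKMS} (see Remark~\ref{rem:wilson}).

\begin{definition}[amplitude]\label{def:amp}
Give each face $f$ a variable $s_f$. At a crossing, number the quadrants $1,2,3,4$ clockwise, starting with the one between the two outgoing edges, and let $s_1,\dots,s_4$ be the variables of their faces. Let $\Delta$ be the weight of the curve which leaves between quadrants $1$ and $2$, and $\Delta'$ the weight of the other curve. The \emph{amplitude} of $\gamma$ is
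\[
\calA(\vec s):=\prod_{\text{crossings}}\sixj{\Delta}{s_1}{s_2}{\Delta'}{s_3}{s_4}.
\]
\end{definition}

\subsection{Main results}

We prove a \emph{crossing extraction} formula and a \emph{cuff capping} formula, and combine them into a state integral.

\begin{theorem}[crossing extraction, Theorem~\ref{thm:extract}]
For every diagram,
\[
\widehat Z_\calF(\vec s)=2^{|\chi(\Sigma_\calF)|}\,\calA(\vec s).
\]
\end{theorem}

\begin{theorem}[cuff capping, Theorem~\ref{thm:cap}]
Let $(\gamma,H)$ be geodesic with $H\ne\calF$, and let the weights be sufficiently large. There is a face $f\notin H$ such that, after analytic continuation in $b_f$ along the imaginary axis,
\[
\lim_{b_f\to2\pi i}\frac{\partial}{\partial b_f}\int_{\RR^H}Z_{H\cup\{f\}}(\vec b,b_f)\,e^{i\vec s\cdot\vec b}\,\dd\vec b=-2\pi i\,\widehat Z_H(\vec s).
\]
\end{theorem}

\begin{theorem}[state integral, Theorem~\ref{thm:main}]
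Let $\rho(s):=s\sinh(2\pi s)/\pi^2$. For every geodesic pair $(\gamma,H)$, all weights $\Delta_j>0$ and all $\vec b\in\RR^H$,
\begin{equation}\label{eq:main}
Z_H(\vec b)=2^{|\chi(\Sigma_H)|}\int_{(0,\infty)^\calF}\calA(\vec s)\prod_{f\in H}\frac{\cos(b_fs_f)}{\pi}\prod_{f\notin H}\rho(s_f)\,\dd\vec s,
\end{equation}
and the integral converges absolutely.
\end{theorem}

\begin{remark}
The density $\rho$ and the factor $\cos(bs)/\pi$ are the disk and trumpet weights of \cite[\S2]{JKMS}. The power of $2$ corresponds to their rescaling $e^{S_0}\to2e^{S_0}$ of the topological coupling.
\end{remark}

\begin{corollary}[integration formula, Corollary~\ref{cor:moduli}]
Let a connected system $\gamma$ of crossing primitive closed geodesics on a surface $\Sigma$ fill the subsurface $Y\cong\Sigma_H$. Then, in the notation of Section~\ref{subsec:moduli},
\[
\int_{\calM_\Sigma(\vec L)}\sum_{\gamma'\in\mathrm{MCG}\cdot\gamma}\ \prod_j\psi_{\Delta_j}(\ell_{\gamma'_j})\;\WP
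=\frac1{N_\gamma}\int Z_H\bigl(\vec b(\vec x)\bigr)\,V_{\Sigma\setminus Y}(\vec x)\prod_n x_n\,\dd x_n,
\]
where $Z_H$ is given by \eqref{eq:main} and $V_{\Sigma\setminus Y}$ is a product of Mirzakhani's volume polynomials.
\end{corollary}

\begin{remark}
Since $\psi_\Delta(\ell)-\psi_{\Delta+1}(\ell)=e^{-\Delta\ell}$, the corollary gives the Laplace transform of each volume function of \cite{AM1}. It therefore determines the average of any function of the lengths.
\end{remark}

Table~\ref{tab} lists the three smallest examples. In the last one, $t_1$ and $t_2$ belong to unpunctured triangles.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c|c|}
\hline
$\Sigma_H$ & $\gamma$ & cuff variables & $\calA$\\ \hline
pair of pants & figure-eight & $s,t_1,t_2$ & $\sixj{\Delta}{s}{t_1}{\Delta}{s}{t_2}$\\ \hline
one-holed torus & slopes $0,\infty$ & $s$ & $\sixj{\Delta}{s}{s}{\Delta}{s}{s}$\\ \hline
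one-holed torus & slopes $0,1,\infty$ & $s$ & $\sixj{\Delta}{s}{t_1}{\Delta}{s}{t_2}^3$\\ \hline
\end{tabular}
\medskip
\caption{Some amplitudes, with all weights equal to $\Delta$.}\label{tab}
\end{table}

\subsection*{Organisation of the paper}
Section~\ref{sec:teich} recalls shearing coordinates and establishes the topological facts that we need about diagrams. Section~\ref{sec:extract} proves crossing extraction and bounds the amplitude. Section~\ref{sec:cap} proves cuff capping. Section~\ref{sec:main} assembles the state integral and passes to moduli space. Appendix~\ref{app:crossing} evaluates the integral attached to one crossing, and Appendix~\ref{app:bigon} contains a bigon argument.

\section{Teichm\"uller spaces and geodesic diagrams}\label{sec:teich}

This section collects background, and shows that the unpunctured faces of a diagram can be punctured one at a time along well-placed arcs or curves.

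\subsection{Shearing coordinates}

\begin{notation}[elementary matrices]
We write
\[
\sD(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
\sL(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
\sU(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
Volume forms are regarded as positive measures.
\end{notation}

\begin{proposition}[shearing coordinates, see \cite{Fo}]\label{prop:shear}
Let $\triangle$ be an ideal triangulation of a punctured surface $\Sigma$.
\begin{enumerate}
\item The shears $\vec z\in\RR^\triangle$ parametrise the pairs $(\vec b,X)$, where $\vec b$ is a vector of signed cuff lengths and $X\in\calT_\Sigma(\vec b)$. A signed cuff length is the sum of the shears of the arcs ending at that puncture.
\item Suppose a closed curve crosses $\triangle$ without backtracking. Its holonomy is the cyclic product of a matrix $\sD(z_e)$ for each arc $e$ crossed and a matrix $\sL(1)$ or $\sU(1)$ for each left or right turn.
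\item $\WP\wedge\dd\vec b=2^{|\chi(\Sigma)|}\,\dd\vec z$.
\end{enumerate}
\end{proposition}

\begin{remark}
The two sides of (3) are proportional because the Weil--Petersson bracket is constant in shearing coordinates \cite{Fo}. The constant is Kontsevich's \cite[Appendix~C]{Ko}, in Wolpert's normalisation. It can also be read off from the cutting formula in \cite[Appendix~D]{HT}: each pair of pants contributes a factor $2$, as its cuff lengths are the pairwise sums of three shears.
\end{remark}

\subsection{Geodesic pairs}

\begin{lemma}[existence]\label{lem:exist}
Consider distinct primitive non-peripheral closed geodesics on a complete hyperbolic surface $\Sigma$ of finite type. Suppose their union is connected and is not a simple curve. Then they are homotopic to the curves of a geodesic pair $(\gamma,H)$, where $\Sigma_H$ is the interior of the subsurface that they fill.
\end{lemma}

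\begin{proof}
Near each point of multiplicity greater than two, replace the strands by nearby geodesic segments in general position, and reconnect them smoothly. The geodesic curvature of the new curves is $C^\infty$-small and is supported on disjoint arcs away from the crossings. Multiply the metric by $e^{2\varphi}$, where $\varphi$ is $C^2$-small, is supported near these arcs, and has normal derivative cancelling the geodesic curvature. The new curves are geodesics, and the curvature is still negative.

Let $Y$ be a regular neighbourhood of their union together with the complementary disks. Then $Y$ is $\pi_1$-injective. The corresponding cover of $\Sigma$ is homeomorphic to the interior of $Y$ and carries the required metric.
\end{proof}

\begin{lemma}[basic properties]\label{lem:basic}
Let $(\gamma,H)$ be geodesic.
\begin{enumerate}
\item The pair $(\gamma,H')$ is geodesic for every $H'\supseteq H$.
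\item The lifts of the $\gamma_j$ to the universal cover of $\Sigma_H$ are embedded lines, any two of which meet at most once. Each $\gamma_j$ is primitive and non-peripheral.
\item The total length $\sum_j\ell_j$ is a proper function of $(\vec b,X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take an isothermal coordinate $\zeta$ centred at a point of an unpunctured face. Multiply the metric by $e^{2\varphi(-\log|\zeta|)}$, where $\varphi$ is convex, vanishes unless $|\zeta|$ is small, and eventually has slope $2$. The exponent is subharmonic off $\zeta=0$, so the new metric is negatively curved. It is also complete.

Part (2) follows from the Cartan--Hadamard theorem and the fact that closed geodesics in negative curvature are in minimal position \cite{FHS}, since every $\gamma_j$ has a crossing.

The geodesic representative of a non-peripheral simple closed curve cannot lie in a face, so $\gamma$ fills $\Sigma_H$. Part (3) is then the standard properness of the length of a filling system (cf.\ \cite{Ke}): in any hyperbolic structure, a given closed curve can be homotoped into the union of the geodesics, so its length is at most a constant times $\sum_j\ell_j$.
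\end{proof}

\subsection{Slits}

\begin{definition}[tight arcs and slits]
Let $\eta\subset\Sigma_H$ be a simple ideal arc or simple closed curve which is transverse to $\gamma$ and avoids its crossings. We call $\eta$ \emph{tight} if, in the universal cover, each lift of $\eta$ meets each lift of each $\gamma_j$ at most once. A \emph{slit} is a tight $\eta$ which meets an unpunctured face and which is
\begin{itemize}
\item an ideal arc, if $H\neq\varnothing$;
\item a non-separating closed curve homotopic to no $\gamma_j^{\pm1}$, if $H=\varnothing$.
\end{itemize}
\end{definition}

A tight arc which meets $\gamma$ is essential. Indeed, if it bounded a disk, then a curve entering the disk would have to leave it.

\begin{lemma}[slits exist]\label{lem:slit}
Every geodesic pair with $H\neq\calF$ has a slit.
\end{lemma}

\begin{proof}
If $H=\varnothing$, take a non-separating simple closed geodesic other than the $\gamma_j$, and move it slightly off the crossings. Now assume $H\ne\varnothing$.

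Suppose first that at some crossing an unpunctured quadrant has two punctured neighbours. Join the punctures of these two faces (which may coincide) by a simple arc that passes around the crossing through the unpunctured quadrant. A lift of this arc meets two different lifted curves, once each. Hence it is a slit.

Otherwise, the union of the closed unpunctured faces is a compact subsurface whose interior angles are all at least $\pi$. Let $U$ be a component, and $\beta$ a boundary circle of $U$. Suppose that $\beta$ bounds a disk in $\Sigma_H$. This disk is a union of unpunctured faces, so it equals $U$. The Gauss--Bonnet formula then gives $2\pi<0$, which is absurd. So $\beta$ is not contractible.

Push $\beta$ into the interior of $U$. Some arc of an ideal triangulation of $\Sigma_H$ cannot be isotoped off $\beta$, and by Lemma~\ref{lem:bigon} that arc has a tight representative. This representative meets the interior of $U$, so it is a slit.
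\end{proof}

\section{Crossing extraction}\label{sec:extract}

In this section every face is punctured. We
\begin{itemize}
\item attach three parameters to each crossing (Lemma~\ref{lem:quad});
\item show that they are global coordinates, in which all cuff lengths and curve lengths are sums over crossings (Proposition~\ref{prop:coords});
\item deduce the product formula and bound it (Theorem~\ref{thm:extract} and Lemma~\ref{lem:decay}).
\end{itemize}

\subsection{The anatomy of a crossing}

Each edge $e$ of $\gamma$ is crossed by a dual ideal arc $e^*$, which joins the punctures on its two sides. The dual arcs cut $\Sigma_\calF$ into ideal quadrilaterals, one for each crossing.

Draw one such quadrilateral in a Poincar\'e disk of Euclidean diameter $1$, with its diagonals meeting at the centre. Its vertices $y_1,\dots,y_4$, numbered as in Definition~\ref{def:amp}, form a rectangle. With $|\cdot|$ denoting Euclidean distance, set
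\[
\lambda=|y_2y_3|=|y_4y_1|,\qquad\mu=|y_1y_2|=|y_3y_4|,\qquad X=\mu^2/\lambda^2 .
\]
Then $\lambda^2+\mu^2=1$, and the shear along a diagonal is $\pm\log X$.

The first curve enters through $y_3y_4$ and leaves through $y_1y_2$. The second enters through $y_2y_3$ and leaves through $y_4y_1$. Take ideal points $x$ and $x'$ beyond the exit sides $y_1y_2$ and $y_4y_1$ respectively. On the two sides crossed by the first curve, \emph{mark} the feet of the perpendiculars from $x$. On the other two sides, mark the feet of the perpendiculars from $x'$. Set
\[
u=\frac{|xy_1|}{|xy_2|},\qquad\tilde u=\frac{|xy_4|}{|xy_3|},\qquad u'=\frac{|x'y_4|}{|x'y_1|},\qquad\tilde u'=\frac{|x'y_3|}{|x'y_2|}.
\]
By \emph{height} at $y_q$ we mean a Busemann function increasing towards $y_q$. Let $\beta_q$ be the height of the mark on $y_qy_{q-1}$ minus the height of the mark on $y_qy_{q+1}$, with indices modulo $4$.

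\begin{lemma}\label{lem:quad}
The logarithms of $u,\tilde u,u',\tilde u'$ are the signed distances from the Euclidean midpoints of the sides to the marks, counted positively towards the right of the curve. Moreover,
\begin{equation}\label{eq:transfer}
\tilde u=\frac{u+\lambda}{\lambda u+1},\qquad\tilde u'=\frac{u'+\mu}{\mu u'+1},
\end{equation}
\begin{equation}\label{eq:beta}
e^{\beta_1}=\frac{\mu uu'}{\lambda},\qquad e^{\beta_2}=\frac{\lambda u}{\mu\tilde u'},\qquad e^{\beta_3}=\frac{\mu}{\lambda\tilde u\tilde u'},\qquad e^{\beta_4}=\frac{\lambda u'}{\mu\tilde u}.
\end{equation}
\end{lemma}

\begin{proof}
Ptolemy's relation gives $\mu|xy_4|=|xy_1|+\lambda|xy_2|$ and $\mu|xy_3|=\lambda|xy_1|+|xy_2|$. This proves the first formula in \eqref{eq:transfer}, and the second is symmetric.

Inversion at a vertex $y$ takes the disk to a half-plane, and a side $yy'$ to a vertical line. The perpendicular from $x$ meets this line at Euclidean height equal to the distance between the images of $x$ and $y'$, which is
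\[
\frac{|xy'|}{|xy|\,|yy'|}.
\]
The midpoint of the side corresponds to $|xy'|=|xy|$. This gives the first claim, and taking ratios gives \eqref{eq:beta}.
\end{proof}

We write \eqref{eq:transfer} as $\log\tilde u=\phi_\lambda(\log u)$ and $\log\tilde u'=\phi_\mu(\log u')$. These maps are contractions of $\RR$, because
\begin{equation}\label{eq:phi}
0<\phi_\lambda'(\log u)=\frac{\mu^2u}{(u+\lambda)(\lambda u+1)}\leqslant\frac{1-\lambda}{1+\lambda}.
\end{equation}

\subsection{Crossing coordinates}

Given a hyperbolic structure on $\Sigma_\calF$ with signed cuff lengths, lift the quadrilateral of a crossing $v$ to the universal cover. Take $x$ and $x'$ to be the forward endpoints of the two lifted curves which pass through it. This defines a triple $(X_v,u_v,u'_v)\in(0,\infty)^3$. We add a diagonal to each quadrilateral and let $\vec z$ be the resulting shearing coordinates.

\begin{proposition}[crossing coordinates]\label{prop:coords}
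The triples $(X_v,u_v,u_v')$ range freely over $(0,\infty)^3$ and form global coordinates. In these coordinates:
\begin{enumerate}
\item $e^{-\ell_j}$ is the product of the derivatives $\phi'$ over the passages of $\gamma_j$ through crossings;
\item $b_f$ is, up to a fixed sign, the sum of the $\beta_q$ over the corners of $f$;
\item $\displaystyle\dd\vec z=\prod_j(1-e^{-\ell_j})\prod_v\frac{\dd X_v}{X_v}\frac{\dd u_v}{u_v}\frac{\dd u'_v}{u'_v}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The arc $e^*$ has two arclength coordinates, measured from its midpoints in the quadrilateral that $e$ leaves and in the quadrilateral that $e$ enters. Let $t_e$ be the first minus the second. The shear along $e^*$ is $\pm t_e$ plus a function of the $X_v$. So $(X_v,t_e)$ are global coordinates, and $\dd\vec z=\prod_v\dd X_v/X_v\prod_e\dd t_e$.

Fix the $X_v$. Let $\xi_e$ be the variable $\log u$ or $\log u'$ of the passage which exits along $e$, and let $\phi_e$ be the contraction of this passage. Let $e^+$ be the edge that follows $e$ on its curve. The two passages adjacent to $e$ use the same ideal point exactly when
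\begin{equation}\label{eq:glue}
t_e=\xi_e-\phi_{e^+}(\xi_{e^+}).
\end{equation}
For given $\vec t$, the system \eqref{eq:glue} has a unique solution $\vec\xi$, by the contraction principle. The composition of the maps $\xi\mapsto t_e+\phi_{e^+}(\xi)$ around $\gamma_j$ is the action of its holonomy on the ideal points ahead of $e^*$. The solution is therefore the attracting fixed point, whose multiplier is $e^{-\ell_j}$. This proves that $\vec\xi\mapsto\vec t$ is a bijection, and it proves (1).

The Jacobian matrix of \eqref{eq:glue} has one cyclic block for each curve. The block of $\gamma_j$ has determinant $1-\prod_e\phi_e'(\xi_e)=1-e^{-\ell_j}$, which proves (3).

Finally, the two marks on each $e^*$ coincide. Around a lift of a puncture, the sum of the $\beta_q$ therefore telescopes to the change of height under the peripheral holonomy. This is the signed cuff length, which proves (2).
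\end{proof}

\begin{remark}
Part (2) is the counterpart of the additivity of neck lengths under crown extraction in \cite{HT}. The Jacobian in (3) is the fixed-point determinant familiar from transfer operators \cite{Ru}, and it cancels the denominator of $\psi_\Delta$. Different coordinates adapted to a curve, also with an explicit Jacobian, are constructed in \cite{AM2}.
\end{remark}

\subsection{The product formula}

Define the \emph{crossing integral}
\begin{equation}\label{eq:R}
R:=\int_{(0,\infty)^3}\phi_\lambda'(\log u)^{\Delta}\,\phi_\mu'(\log u')^{\Delta'}\,e^{i(s_1\beta_1+\dots+s_4\beta_4)}\,\frac{\dd X}{X}\frac{\dd u}{u}\frac{\dd u'}{u'} .
\end{equation}
For an edge $e$ of weight $\Delta_e$, let $s_l$ and $s_r$ be the variables on its left and right, and set
\[
\Gamma_e:=\Gamma(\Delta_e\pm is_l\pm is_r),\qquad\Gamma_e^\circ:=\Gamma(\Delta_e+is_r-is_l).
\]
Every edge has two ends, so $\calA=\prod_e\Gamma_e\prod_v\WW_v$. In this form, $\calA$ is holomorphic in the weights for $\mathrm{Re}\,\Delta_j>0$.

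\begin{theorem}[crossing extraction]\label{thm:extract}
The function $Z_\calF$ is integrable, and $\widehat Z_\calF=2^{|\chi(\Sigma_\calF)|}\calA$. In particular, $\calA$ is even in each variable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:R}, the integral $R$ converges absolutely and
\[
R=\WW\cdot\prod_{e\text{ incoming}}\Gamma^\circ_e\prod_{e\text{ outgoing}}\frac{\Gamma_e}{\Gamma_e^\circ}.
\]
Each edge is incoming once and outgoing once, so $\prod_vR_v=\calA$. On the other hand, Propositions~\ref{prop:shear}(3) and~\ref{prop:coords} give
\[
\widehat Z_\calF(\vec s)=2^{|\chi(\Sigma_\calF)|}\int e^{-\sum_j\Delta_j\ell_j}\,e^{i\vec s\cdot\vec b}\prod_v\frac{\dd X_v}{X_v}\frac{\dd u_v}{u_v}\frac{\dd u'_v}{u'_v}=2^{|\chi(\Sigma_\calF)|}\prod_vR_v .
\]
The sign in Proposition~\ref{prop:coords}(2) does not matter, since $Z_\calF$ is even in each $b_f$.
\end{proof}

The next bound uses angles to secure convergence, as in the state integrals of Andersen and Kashaev \cite{AK}.

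\begin{lemma}[decay of the amplitude]\label{lem:decay}
Let $(\gamma,H)$ be geodesic. There are constants $\kappa_f>0$, with $\kappa_f>2\pi$ for $f\notin H$, such that
\[
|\calA(\vec s)|\leqslant C\exp\Bigl(-\sum_f\kappa_f|s_f|\Bigr)\qquad(\vec s\in\RR^\calF),
\]
locally uniformly in the weights for $\mathrm{Re}\,\Delta_j>0$.
\end{lemma}

\begin{proof}
Multiply the bounds \eqref{eq:Rbound} over all crossings. Their first exponential factors cancel edge by edge. Now let $\theta_q\in(0,\pi)$ be the angle of the $q$-th quadrant in the negatively curved metric. Since $\theta_1=\theta_3=\pi-\theta_2=\pi-\theta_4$, we have
\[
\pi\max(|s_1|+|s_3|,|s_2|+|s_4|)\geqslant\sum_q(\pi-\theta_q)|s_q| .
\]
So we may take for $\kappa_f$ any number smaller than the sum of the exterior angles of $f$. This sum is positive, and by Gauss--Bonnet it exceeds $2\pi$ when $f$ is unpunctured.
\end{proof}

\section{Cuff capping}\label{sec:cap}

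Fix a geodesic pair $(\gamma,H)$, a slit $\eta$, and a point $p\in\eta$ in an unpunctured face $f$. Set $H'=H\cup\{f\}$, so that $\Sigma_{H'}=\Sigma_H\setminus\{p\}$. In this section, we
\begin{itemize}
\item find coordinates in which the length $b$ of the new cuff enters through a single equation (Proposition~\ref{prop:slit});
\item estimate the integrand in these coordinates (Lemma~\ref{lem:est});
\item continue $b$ to $2\pi i$ and differentiate (Theorem~\ref{thm:cap}).
\end{itemize}

\subsection{Slit coordinates}

\begin{notation}[monomials and words]
Below, $\calE$ is a real vector space with a Lebesgue measure $\dd\omega$ and a non-zero linear form $\delta$.
\begin{itemize}
\item If $H\ne\varnothing$, then $\calE_+:=\calE$ and $r_1=r_2:=1$.
\item If $H=\varnothing$, then $\delta=l_1-l_2$ for independent linear forms $l_1,l_2$. We set $\calE_+:=\{l_1,l_2>0\}$ and $r_\nu:=(1-e^{-l_\nu})^{-1}$.
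\end{itemize}
A \emph{monomial} is the exponential of a linear form on $\calE$, multiplied by non-negative integer powers of $r_1$ and $r_2$. A \emph{word} is a cyclic product of letters $\sD$, whose arguments are linear forms, and letters $\sL,\sU$, whose arguments are $\mathfrak m$, $\mathfrak mx$ or $\mathfrak my$ for monomials $\mathfrak m$. Here $x$ and $y$ are two further real variables.
\end{notation}

\begin{proposition}[slit coordinates]\label{prop:slit}
One can choose $\calE$, and a word with trace $T_j(\omega,x,y)$ for each $j$, so that the following hold.
\begin{enumerate}
\item For each $b\in\RR$, the structures on $\Sigma_{H'}$ with $b_f=b$ are parametrised by $(\omega,x)\in\calE_+\times(0,\infty)$. The other signed cuff lengths $\vec b(\omega)$ are linear in $\omega$, and $\WP\wedge\dd\vec b=\dd\omega\,\dd x/x$. Moreover $2\cosh(\ell_j/2)=T_j(\omega,x,y)$, where
\begin{equation}\label{eq:xy}
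xy=2\cosh(b/2)+2\cosh(\delta/2).
\end{equation}
\item The structures on $\Sigma_H$ are parametrised by $\omega\in\calE_+\cap\{\delta=0\}$. Their signed cuff lengths are $\vec b(\omega)$, we have $\WP\wedge\dd\vec b=\dd\omega/\dd\delta$, and $2\cosh(\ell_j/2)=T_j(\omega,0,0)$.
\item Every word contains an $\sL$ and a $\sU$ whose arguments are monomials. Each of $x,y$ occurs in some word. If $H=\varnothing$, each $r_\nu$ occurs in a monomial argument.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat arcs and closed curves separately. Write $\chi=\chi(\Sigma_H)$.\medskip

\noindent\textsc{Arc case.} Extend $\eta$ to an ideal triangulation of $\Sigma_H$. Replace $\eta$ by four arcs: two parallel copies, with shears $t_1,t_2$, and the two halves of $\eta\setminus\{p\}$, with shears $z_1,z_2$. This triangulates $\Sigma_{H'}$, and $b=z_1+z_2$.

Since $\eta$ is tight, all backtracking of the $\gamma_j$ can be removed without moving their passages across $\eta$. The holonomy word on $\Sigma_{H'}$ is therefore obtained from the one on $\Sigma_H$ by replacing each letter $\sD(z_\eta)$ with one of
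\begin{align*}
\sD(t_1)\sL(1)\sD(z_1)\sL(1)\sD(t_2)&=\sL(e^{-a_1/2}y)\,\sD(a_1),\\
\sD(t_1)\sU(1)\sD(z_2)\sU(1)\sD(t_2)&=\sD(a_2)\,\sU(e^{-a_2/2}x),
\end{align*}
or with a transpose of one of these for passages in the opposite direction. Here
\[
a_\nu=t_1+t_2+z_\nu,\qquad x=2\cosh\tfrac{z_2}2\,e^{(t_1-t_2)/2},\qquad y=2\cosh\tfrac{z_1}2\,e^{(t_2-t_1)/2}.
\]

Let $\omega$ consist of $a_1,a_2$ and the remaining shears $\vec z\,'$. Put $\delta=a_1-a_2$ and $\dd\omega=2^{|\chi|}\,\dd a_1\,\dd a_2\,\dd\vec z\,'$. Then \eqref{eq:xy} holds. The two ends of $\eta$ contribute $a_1$ and $a_2$ to the cuff lengths. The map $(t_1,t_2,z_1,z_2)\mapsto(b,a_1,a_2,\log x)$ is a diffeomorphism of $\RR^4$ with Jacobian $\pm2$. Since $|\chi(\Sigma_{H'})|=|\chi|+1$, Proposition~\ref{prop:shear} gives (1).

Setting $x=y=0$ and $a_1=a_2=z_\eta$ gives (2). Each half of $\eta$ runs from $f$ to a punctured face and so meets $\gamma$. Hence both $x$ and $y$ occur.\medskip

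\noindent\textsc{Closed case.} A thin annulus around $\eta$, with $p$ removed, is a pair of pants $P$. Call its other two cuffs $\eta_1,\eta_2$, and its complement $\Sigma_0$. Triangulate $\Sigma_0$. Its hyperbolic structures are parametrised by the shears $\vec z$ for which the signed lengths $l_1,l_2$ of $\eta_1,\eta_2$ are positive.

For each $\nu$, choose an arc end which spirals to $\eta_\nu$, with the base point given by an adjacent triangle. Transport this point to $\eta_\nu$ along a horocycle centred at the ideal point shared by their lifts. We obtain a base point on $\eta_\nu$. The length $h_\nu$ of the horocyclic segment is a geometric series with ratio $e^{-l_\nu}$. So $h_\nu$ equals $r_\nu$ times a finite sum of exponentials of linear forms in $\vec z$.

The passages of $\gamma$ across $P$ are disjoint, so they are all parallel to one reference arc. Thus each $\gamma_j$ is homotopic in $\Sigma_{H'}$ either to a curve in $\Sigma_0$, or to a concatenation of copies of the reference arc and of paths in $\Sigma_0$ between base points. By tightness, each such path joins two different lifts of the boundary of $\Sigma_0$. Its transfer matrix has the form
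\[
\sD(nl_\nu)\cdot\bigl(\sL\text{ or }\sU\bigr)(h_\nu)\cdot W\cdot\bigl(\sL\text{ or }\sU\bigr)(h_{\nu'})\cdot\sD(n'l_{\nu'}),
\]
where $n,n'\in\ZZ$ and $W$ is a finite product as in Proposition~\ref{prop:shear}(2). The two unipotent factors account for the infinitely many spiralling arcs crossed at the two ends. They split into letters with monomial arguments.

Let $d$ be the length of the seam of $P$ from $\eta_1$ to $\eta_2$. Let $\tau_1,\tau_2$ be the signed displacements between its feet and the base points. The transfer matrix of the reference arc is
\[
\sD(\tau_1)\begin{pmatrix}\cosh\frac d2&\sinh\frac d2\\\sinh\frac d2&\cosh\frac d2\end{pmatrix}\sD(\tau_2)=\sL(\mathfrak my)\,\sU(x)\,\sD(\tau),
\]
or its transpose in the opposite direction. Here $\mathfrak m=r_1r_2e^{-(l_1+l_2)/2}$, and
\[
\tau=\tau_1+\tau_2+2\log\cosh\tfrac d2,\qquad x=\tfrac12e^{\tau_1}\sinh d,\qquad\mathfrak mxy=\sinh^2\tfrac d2 .
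\]
The right-angled hexagon formula
\[
\cosh d=\frac{\cosh(b/2)+\cosh(l_1/2)\cosh(l_2/2)}{\sinh(l_1/2)\sinh(l_2/2)}
\]
turns the last equation into \eqref{eq:xy}.

Put $\omega=(\vec z,\tau)$ and $\dd\omega=2^{|\chi|}\dd\vec z\,\dd\tau$. The $\tau_\nu$ are Fenchel--Nielsen twists, up to signs and functions of $(\vec z,b)$. Hence the volume form of $\Sigma_{H'}$ is
\[
\WP_{\Sigma_0}\,\dd l_1\,\dd l_2\,\dd\tau_1\,\dd\tau_2=\dd\omega\,\frac{\dd x}x,
\]
which proves (1). When $\delta=0$, gluing $\eta_1$ to $\eta_2$ with twist $\tau$ gives a structure on $\Sigma_H$. In it the reference arc has matrix $\sD(\tau)$, and the volume form is $\WP_{\Sigma_0}\,\dd l_1\,\dd\tau=\dd\omega/\dd\delta$. This proves (2). As $\gamma$ meets $\eta$, all of $x,y,r_1,r_2$ occur.\medskip

It remains to prove the first claim of (3), in both cases. If it failed, then all letters of some word would be upper triangular at $x=y=0$, or all would be lower triangular. The holonomy of $\gamma_j$ on $\Sigma_H$ would then fix an endpoint of a lift of a triangulation arc or of $\eta$. So $\gamma_j$ would be peripheral or a power of $\eta$. This is excluded by Lemma~\ref{lem:basic}(2) and the definition of a slit.
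\end{proof}

\begin{remark}
That a cuff can be made to enter holonomies only through $2\cosh(b/2)$, which may then be replaced by the cosine of a half-angle, is a device used by Chekhov and Shapiro \cite{CS} for orbifold points.
\end{remark}

\subsection{Positivity and estimates}

Expand each letter $\sL$ or $\sU$ as the identity plus an off-diagonal matrix. We find
\begin{equation}\label{eq:expand}
T_j=\Lambda_j+\Lambda_j^{-1}+\bigl(\text{a sum of terms }\mathfrak m\,x^ny^{n'}\bigr),
\end{equation}
where $\Lambda_j$ is the exponential of a linear form. Every pair of letters $\sL(t),\sU(t')$ in the word contributes a term equal to $tt'$ times such an exponential. In particular, $T_j-2$ is a polynomial in $x,y$ with non-negative coefficients.

In terms of the trace $T=2\cosh(\ell/2)$, the weight $\psi_\Delta(\ell)$ equals
\[
g_\Delta(T)=\frac1{\sqrt{T^2-4}}\Bigl(\frac{T+\sqrt{T^2-4}}2\Bigr)^{1-2\Delta},
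\]
which is holomorphic for $\mathrm{Re}\,T>2$. Put $G(\omega,x,y):=\prod_jg_{\Delta_j}(T_j)$.

\begin{lemma}\label{lem:est}
Suppose that all weights are sufficiently large.
\begin{enumerate}
\item For $\omega\in\calE_+$ with $|\delta|\leqslant1$, and all $x,y\geqslant0$,
\[
G+|\partial_yG|\leqslant Ce^{-|\omega|}(1+y)^{-2}.
\]
\item For any geodesic pair with at least one puncture, $\prod_j\psi_{\Delta_j}(\ell_j)\leqslant Ce^{-|\vec z|}$ in shearing coordinates. Its Teichm\"uller integral is therefore a continuous and integrable function of $\vec b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T_{\max}=\max_jT_j$ and $\Xi=e^{|\omega|}r_1r_2(1+x)(1+y)$. Until the last step, the constants $c,C>0$ do not depend on the weights.

We first show that $T_{\max}\geqslant ce^{c|\omega|}$. Let $Q(\omega)$ be obtained from $\sum_jT_j$ by setting $x=y=0$ and $r_1=r_2=1$. Then $Q\leqslant\sum_jT_j$, and $Q=\sum_ne^{\alpha_n}$ for finitely many linear forms $\alpha_n$. Let $\calE_0$ be the closure of $\calE_+\cap\{\delta=0\}$, and fix $\omega_*\in\calE_+\cap\{\delta=0\}$. For non-zero $v\in\calE_0$, the $r_\nu$ are bounded on the ray $\omega_*+tv$, $t\geqslant0$. So $Q\to\infty$ along this ray, by Proposition~\ref{prop:slit}(2) and Lemma~\ref{lem:basic}(3). Hence $\max_n\alpha_n(v)>0$, and by compactness $\max_n\alpha_n(v)\geqslant c|v|$ on $\calE_0$. The claim follows, because the region $|\delta|\leqslant1$ of $\calE_+$ lies within bounded distance of $\calE_0$.

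Every monomial in the words is at least $e^{-C|\omega|}$. So \eqref{eq:expand} and Proposition~\ref{prop:slit}(3) give
\[
T_j-2\geqslant e^{-C|\omega|},\qquad T_{\max}\geqslant e^{-C|\omega|}\max(x,y,r_1,r_2).
\]
Combined with the previous paragraph, this shows $\Xi\leqslant C\,T_{\max}^C$. We also have $\partial_yT_j\leqslant C\,\Xi^C$.

Finally, $g_\Delta(T)+|g_\Delta'(T)|\leqslant C_\Delta\bigl(1+(T-2)^{-3/2}\bigr)T^{-2\Delta}$ for $T>2$. Therefore
\[
G+|\partial_yG|\leqslant C_{\vec\Delta}\;\Xi^C\,T_{\max}^{-2\min_j\Delta_j},
\]
which is $O(\Xi^{-2})$ for large weights. This proves (1).

The bound in (2) follows from the same argument with $x,y,\delta,r_\nu$ absent, since a non-peripheral curve turns both left and right. The Teichm\"uller integral is the integral over a fibre of the linear map $\vec z\mapsto\vec b$, so it is continuous by dominated convergence.
\end{proof}

\subsection{A dilaton-type equation}

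\begin{theorem}[cuff capping]\label{thm:cap}
Suppose that all weights are sufficiently large, and fix $\vec s\in\RR^H$. There is a function $I$, holomorphic near the interval $(-2,\infty)$, such that
\begin{equation}\label{eq:I}
I\bigl(2\cosh\tfrac b2\bigr)=\int_{\RR^H}Z_{H'}(\vec b,b)\,e^{i\vec s\cdot\vec b}\,\dd\vec b\qquad(b\in\RR),
\end{equation}
and
\begin{equation}\label{eq:cap}
\lim_{\theta\uparrow2\pi}\frac{\dd}{\dd\theta}I\bigl(2\cos\tfrac\theta2\bigr)=2\pi\,\widehat Z_H(\vec s).
\end{equation}
\end{theorem}

\begin{proof}
Write $\Pi=m+2\cosh(\delta/2)$, and define
\[
I(m):=\int_{\calE_+}e^{i\vec s\cdot\vec b(\omega)}\int_0^\infty G\Bigl(\omega,x,\frac\Pi x\Bigr)\frac{\dd x}x\,\dd\omega .
\]
Proposition~\ref{prop:slit}(1) gives \eqref{eq:I}. The integral converges absolutely at $m=2$, by Lemma~\ref{lem:est}(2) applied to $(\gamma,H')$.\medskip

\noindent\textsc{Analyticity.} Changing $m$ from $2$ to another value multiplies $y$ by
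\[
\zeta=\frac{m+2\cosh(\delta/2)}{2+2\cosh(\delta/2)}.
\]
By \eqref{eq:expand}, this multiplies $T_j-2$ by a convex combination of boundedly many powers of $\zeta$. Let $m$ vary in a small complex neighbourhood of a point of $(-2,\infty)$. Then $|\zeta|$ is bounded above and below and $\arg\zeta$ is small, uniformly in $\delta$. So these convex combinations lie in a compact subset $K$ of the right half-plane.

The function $g_\Delta(2+t)$ behaves like a power of $t$ at $0$ and at $\infty$. Hence $|g_\Delta(2+\zeta't)|\leqslant Cg_\Delta(2+t)$ for $\zeta'\in K$ and $t>0$. The integrand is thus dominated by a multiple of its modulus at $m=2$. So $I$ is holomorphic, and we may differentiate under the integral sign.

On the region $|\delta|\geqslant1$, the same argument also works near $m=-2$. Since $\dd m/\dd\theta=-\sin(\theta/2)$ tends to $0$, this region does not contribute to \eqref{eq:cap}.\medskip

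\noindent\textsc{The limit.} On the region $|\delta|\leqslant1$, differentiate and then substitute $y=\Pi/x$. The contribution to the derivative is
\[
\int_{-1}^1\frac{\sin(\theta/2)}{2\cosh(\delta/2)+2\cos(\theta/2)}\;\Phi(\delta,\Pi)\,\dd\delta,
\]
where $\Phi$ is the following integral over a level set of $\delta$ in $\calE_+$:
\[
\Phi(\delta,\Pi):=-\int e^{i\vec s\cdot\vec b(\omega)}\int_0^\infty(\partial_yG)\Bigl(\omega,\frac\Pi y,y\Bigr)\,\dd y\,\frac{\dd\omega}{\dd\delta}.
\]
By Lemma~\ref{lem:est}(1), $\Phi$ is bounded. By dominated convergence and Proposition~\ref{prop:slit}(2), its limit as $(\delta,\Pi)\to(0,0)$ is
\[
-\int_{\delta=0}e^{i\vec s\cdot\vec b}\int_0^\infty\partial_yG(\omega,0,y)\,\dd y\,\frac{\dd\omega}{\dd\delta}
=\int_{\delta=0}e^{i\vec s\cdot\vec b}\,G(\omega,0,0)\,\frac{\dd\omega}{\dd\delta}=\widehat Z_H(\vec s).
\]
The kernel multiplying $\Phi$ is positive and has total mass $\theta$ on $\RR$. As $\theta\uparrow2\pi$, this mass concentrates at $\delta=0$, where $\Pi\to0$. This proves \eqref{eq:cap}.
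\end{proof}

\begin{remark}
The last step resembles Harish-Chandra's limit formula, which recovers the value of a function at the identity of $\mathrm{SL}_2(\RR)$ from the derivative of its elliptic orbital integrals.
\end{remark}

\section{The integration formula}\label{sec:main}

\subsection{The state integral}

\begin{theorem}\label{thm:main}
Equation~\eqref{eq:main} holds for every geodesic pair $(\gamma,H)$, all weights $\Delta_j>0$ and all $\vec b\in\RR^H$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:decay}, the right-hand side of \eqref{eq:main} converges absolutely and is holomorphic in the weights for $\mathrm{Re}\,\Delta_j>0$.

By Lemmas~\ref{lem:basic}(1) and~\ref{lem:slit}, there is a chain $H=H_0\subset H_1\subset\dots\subset H_N=\calF$ in which each step punctures one face met by a slit. Assume for now that the weights are large enough for Lemma~\ref{lem:est} and Theorem~\ref{thm:cap} to apply throughout the chain. We show by downward induction on $n$ that
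\begin{equation}\label{eq:ind}
\widehat Z_{H_n}=2^{|\chi(\Sigma_{H_n})|}\int_{(0,\infty)^{\calF\setminus H_n}}\calA\prod_{f\notin H_n}\rho(s_f)\,\dd s_f .
\end{equation}

The case $n=N$ is Theorem~\ref{thm:extract}. Suppose that \eqref{eq:ind} holds for $H_{n+1}=H_n\cup\{f\}$. Then $\widehat Z_{H_{n+1}}(\vec s,s_f)$ is even in $s_f$ and is $O(e^{-\kappa_f|s_f|})$, with $\kappa_f>2\pi$. Fourier inversion in \eqref{eq:I} gives
\[
I\bigl(2\cosh\tfrac b2\bigr)=\int_0^\infty\frac{\cos(bs_f)}\pi\,\widehat Z_{H_{n+1}}(\vec s,s_f)\,\dd s_f\qquad(b\in\RR).
\]
The right-hand side is holomorphic for $|\mathrm{Im}\,b|<\kappa_f$. So the identity persists at $b=i\theta$ for $0\leqslant\theta<2\pi$. Now \eqref{eq:cap} gives
\[
\widehat Z_{H_n}(\vec s)=\int_0^\infty\frac{s_f\sinh(2\pi s_f)}{2\pi^2}\,\widehat Z_{H_{n+1}}(\vec s,s_f)\,\dd s_f .
\]
The kernel is $\rho(s_f)/2$, and $|\chi|$ has dropped by one. This completes the induction.

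Take $n=0$ and invert the Fourier transform in the remaining variables. Since $Z_H$ is continuous by Lemma~\ref{lem:est}(2), we obtain \eqref{eq:main} for all $\vec b$ when the weights are large.

For arbitrary positive weights, fix $\vec b$ and replace every $\Delta_j$ by $\Delta_j+t$. The left-hand side of \eqref{eq:main} becomes the Laplace transform in $t$ of a positive measure on $[0,\infty)$. For large $t$ it converges and agrees with the right-hand side, which is holomorphic for $\mathrm{Re}\,t>-\min_j\Delta_j$. By Landau's theorem \cite[Chapter~II, \S5]{Wid}, the Laplace transform of a positive measure is singular at its abscissa of convergence. Hence it converges at $t=0$, and the identity holds there.
\end{proof}

\subsection{Integrals over moduli space}\label{subsec:moduli}

Let $\Sigma$ be a surface with cuff lengths $\vec L$. Let $\gamma$ be an ordered system of oriented curves on $\Sigma$ as in Lemma~\ref{lem:exist}, filling the subsurface $Y$. We write:
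\begin{itemize}
\item $\alpha_1,\dots,\alpha_q$ for the distinct isotopy classes of components of $\partial Y$ which are non-peripheral in $\Sigma$;
\item $\vec b(\vec x)$ for the cuff lengths of $Y$ when each $\alpha_n$ has length $x_n$;
\item $V_{\Sigma\setminus Y}(\vec x)$ for the product of the Weil--Petersson volumes of the moduli spaces of those components of $\Sigma\setminus Y$ which are not annuli;
\item $G_0$ for the group of mapping classes supported outside $Y$, and $N_\gamma$ for its index in the stabiliser of $\gamma$. The index is finite because $\gamma$ fills $Y$.
\end{itemize}
Integrals over quotients are taken in the orbifold sense, so that $V_{1,1}(b)=(b^2+4\pi^2)/48$.

\begin{corollary}\label{cor:moduli}
With $Z_H$ given by \eqref{eq:main},
\begin{multline*}
\int_{\calM_\Sigma(\vec L)}\sum_{\gamma'\in\mathrm{MCG}\cdot\gamma}\ \prod_j\psi_{\Delta_j}(\ell_{\gamma'_j})\;\WP\\
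=\frac1{N_\gamma}\int_{(0,\infty)^q}Z_H\bigl(\vec b(\vec x)\bigr)\,V_{\Sigma\setminus Y}(\vec x)\prod_{n=1}^qx_n\,\dd x_n .
\end{multline*}
\end{corollary}

\begin{proof}
We unfold as in \cite{Mi,AM1}. The left-hand side is $1/N_\gamma$ times the integral of $\prod_j\psi_{\Delta_j}(\ell_j)$ over $\calT_\Sigma(\vec L)/G_0$. The group $G_0$ is an extension of the mapping class groups of the non-annular complementary components by the Dehn twists about the $\alpha_n$.

Use a pants decomposition which contains the $\alpha_n$. The twist about $\alpha_n$ integrates to $x_n$, and the complementary components integrate to $V_{\Sigma\setminus Y}(\vec x)$. What remains is the integral over the whole Teichm\"uller space of $Y$, and Theorem~\ref{thm:main} evaluates it.
\end{proof}

\appendix

\section{The crossing integral}\label{app:crossing}

Set $A=s_1+s_2$, $B=s_3+s_4$, $A'=s_1+s_4$ and $B'=s_2+s_3$. These are the sums $s_l+s_r$ for the outgoing edges ($A,A'$) and the incoming edges ($B,B'$).

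\begin{lemma}\label{lem:R}
For $\mathrm{Re}\,\Delta,\mathrm{Re}\,\Delta'>0$, the integral \eqref{eq:R} converges absolutely, and
\begin{equation}\label{eq:Rval}
R=\frac{\Gamma(\Delta-iA)\,\Gamma(\Delta'+iA')}{\Gamma(\Delta+iB)\,\Gamma(\Delta'-iB')}\,\MM
=\WW\prod_{e\text{ incoming}}\Gamma^\circ_e\prod_{e\text{ outgoing}}\frac{\Gamma_e}{\Gamma_e^\circ}.
\end{equation}
Moreover, locally uniformly in $\Delta$ and $\Delta'$,
\begin{equation}\label{eq:Rbound}
|R|\leqslant C(1+|\vec s|)^C\,e^{\frac\pi2(|B|+|B'|-|A|-|A'|)}\,e^{-\pi\max(|s_1|+|s_3|,\,|s_2|+|s_4|)} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:beta},
\[
R=\int_0^\infty\Bigl(\frac\mu\lambda\Bigr)^{i(s_1-s_2+s_3-s_4)}J_{\Delta,\lambda}(A,B)\,J_{\Delta',\mu}(A',B')\,\frac{\dd X}X,
\]
where
\[
J_{\Delta,\lambda}(A,B):=\int_0^\infty\phi'_\lambda(\log u)^\Delta\,u^{iA}\,\tilde u^{-iB}\,\frac{\dd u}u .
\]
The substitution $u\mapsto1/u$ inverts $\tilde u$, so $J_{\Delta,\lambda}(A,B)=J_{\Delta,\lambda}(-A,-B)$. The substitution $u=t/\lambda$, together with \eqref{eq:phi} and Euler's integral, gives
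\begin{align*}
J_{\Delta,\lambda}(A,B)&=\lambda^{-i(A+B)}X^\Delta\int_0^\infty t^{\Delta+iA-1}(1+t)^{-\Delta+iB}\bigl(1+(1+X)t\bigr)^{-\Delta-iB}\,\dd t\\
&=\lambda^{-i(A+B)}\,\frac{\Gamma(\Delta-iA)}{\Gamma(\Delta+iB)}\,h_{\Delta,A,B}(X).
\end{align*}
Here, by Barnes' integral \cite[\S15.6]{DLMF}, for any $0<c<\mathrm{Re}\,\Delta$,
\begin{align}
h_{\Delta,A,B}(X)&:=\frac{\Gamma(\Delta+iA)\Gamma(\Delta+iB)}{\Gamma(2\Delta)}\,X^\Delta\,{}_2F_1(\Delta+iA,\Delta+iB;2\Delta;-X)\notag\\
&=\frac1{2\pi i}\int_{\mathrm{Re}\,w=c}\frac{\Gamma(w+iA)\Gamma(w+iB)\Gamma(\Delta-w)}{\Gamma(\Delta+w)}\,X^w\,\dd w.\label{eq:barnes}
\end{align}
In particular $h_{\Delta,A,B}(X)=O(X^c)$ on $(0,\infty)$ for each such $c$. Applying this with $\vec s=0$ and real weights shows that \eqref{eq:R} converges absolutely.

Use the arguments $(A,B)$ in the first factor $J$, and $(-A',-B')$ in the second. Since $A+B=A'+B'$, the powers of $\lambda$ and $\mu$ combine to $X^{i\sigma}$, where $\sigma=s_1+s_3$. Thus
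\begin{equation}\label{eq:Rmid}
R=\frac{\Gamma(\Delta-iA)\,\Gamma(\Delta'+iA')}{\Gamma(\Delta+iB)\,\Gamma(\Delta'-iB')}\int_0^\infty X^{i\sigma}\,h_{\Delta,A,B}(X)\,h_{\Delta',-A',-B'}(X^{-1})\,\frac{\dd X}X .
\end{equation}
Insert \eqref{eq:barnes} for the first factor $h$, and exchange the integrals. By Mellin inversion of \eqref{eq:barnes}, the integral over $X$ equals
\[
\frac{\Gamma(w+i\sigma-iA')\,\Gamma(w+i\sigma-iB')\,\Gamma(\Delta'-w-i\sigma)}{\Gamma(\Delta'+w+i\sigma)}.
\]
As $\sigma-A'=s_3-s_4$ and $\sigma-B'=s_1-s_2$, the integral in \eqref{eq:Rmid} is $\MM$. This is the first equality in \eqref{eq:Rval}.

The (left, right) quadrants are $(1,2)$ and $(4,1)$ for the outgoing edges, and $(4,3)$ and $(3,2)$ for the incoming edges. The second equality follows by comparing gamma factors with Definition~\ref{def:6j}.

For the bound, write $w=c+it$ and apply Stirling's formula. Up to polynomial factors, the integrand of $\MM$ has size
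\[
\exp\bigl(-\pi\max(|t+s_1|,|s_2|)-\pi\max(|t+s_3|,|s_4|)\bigr).
\]
This proves \eqref{eq:Rbound} with $|s_2|+|s_4|$ in place of the maximum.

Now use instead the arguments $(-A,-B)$ and $(A',B')$. We obtain \eqref{eq:Rmid} with $A,B,A',B'$ negated and with $\sigma=-s_2-s_4$. The first four gamma factors of $\MM$ become $\Gamma(w-is_2\pm is_1)\Gamma(w-is_4\pm is_3)$. The same estimate then gives the bound with $|s_1|+|s_3|$.
\end{proof}

\begin{remark}[the Wilson function]\label{rem:wilson}
In this remark only, put $a=\Delta+is_1$, $b=\Delta-is_1$, $c=\Delta'+is_3$, $d=\Delta'-is_3$, $\tilde a=(a+b+c-d)/2$ and $\tilde d=(d+b+c-a)/2$. For $d-a\notin\ZZ$, closing the contour of $\MM$ to the right gives
\[
\WW=\frac{\Gamma(d-a)\ {}_4F_3\Bigl(\begin{smallmatrix}a+is_2,\ a-is_2,\ \tilde a+is_4,\ \tilde a-is_4\\a+b,\ a+c,\ 1+a-d\end{smallmatrix};1\Bigr)}{\Gamma(a+b)\,\Gamma(a+c)\,\Gamma(d\pm is_2)\,\Gamma(\tilde d\pm is_4)}+(a\leftrightarrow d).
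\]
This is the Wilson function of \cite{Gr}, in the form used in \cite{MTV}.
\end{remark}

\section{Removing bigons}\label{app:bigon}

The following is a variant of a standard argument (cf.\ \cite{HS}).

\begin{lemma}\label{lem:bigon}
Let $(\gamma,H)$ be geodesic. Every essential simple ideal arc on $\Sigma_H$ is isotopic to a tight arc.
\end{lemma}

\begin{proof}
Choose a representative $\eta$ in general position with as few intersections with $\gamma$ as possible, and suppose that it is not tight. Then the universal cover contains a disk $B$ bounded by a subarc $a$ of a lift $\tilde\eta$ and a subarc $c$ of a lifted curve $\tilde\gamma$. Choose $B$ minimal under inclusion.

By minimality, the lifts of $\eta$ meet $B$ only in $a$, and no lifted curve runs through the interior of $B$ from $a$ to $a$. By Lemma~\ref{lem:basic}(2), none runs from $c$ to $c$. So all strands through $B$ join $a$ to $c$.

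Suppose that $B$ meets $gB$ for a deck transformation $g\neq1$. Since $g\tilde\eta\neq\tilde\eta$, the arc $ga$ misses $B$ and the arc $a$ misses $gB$. Hence $gc$ meets $c$, and the endpoints of $gc$ lie outside $B$. If $g\tilde\gamma\ne\tilde\gamma$, then $gc$ crosses $c$ at least twice, contradicting Lemma~\ref{lem:basic}(2). If $g\tilde\gamma=\tilde\gamma$, then one of the intervals $c$ and $gc$ contains an endpoint of the other, which is also impossible.

Thus $B$ embeds in $\Sigma_H$. Pushing $\eta$ across it removes two intersections with $\gamma$, contrary to the choice of $\eta$.
\end{proof}

\end{document}
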